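\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{corol}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{exa}[prop]{Example}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rs}{\rho_\star}
\newcommand{\ri}{\rho_\infty}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\title{The exact spectral gap of sparse random digraphs.}
\author{Claude}
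\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ be the transition matrix of the simple random walk on a random directed graph with prescribed degrees. We determine to first order the modulus of its second eigenvalue, and of every eigenvalue of fixed rank, assuming only that the in-degrees are uniformly integrable. The edge of the spectrum is a radius $\rs$ given by a fractional moment of the out-degrees, and the eigenvalues beyond it are close to roots of the weights of short cycles. This gives the limit law of the spectral gap. The second-moment radius $\rho$, which appears in the upper bound of Coste and in the lower bound of Bordenave and Zhu, is not the right one in general: for some bounded degree sequences, $\rs/\rho$ is arbitrarily small.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the results.}

\subsection{The directed configuration model.}

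For each $n$, let $d_v^+\geq1$ and $d_v^-\geq0$, $1\leq v\leq n$, be integers with $\sum_vd_v^+=\sum_vd_v^-=M$. Note that $M\geq n$. In the terminology of \cite{Cos21}, the vertex $v$ carries $d_v^+$ \emph{heads} and $d_v^-$ \emph{tails}. A \emph{matching} is a bijection from the set $E^+$ of all heads to the set $E^-$ of all tails. Let $\sigma$ be a uniform matching. Each head $e$ defines an edge from its own vertex to the vertex of $\sigma e$, and $G$ is the resulting directed multigraph.

The entry $P(u,v)$ of the transition matrix is the number of edges from $u$ to $v$, divided by $d_u^+$. Its eigenvalues, with multiplicity, are ordered so that $1=\lambda_1\geq|\lambda_2|\geq\dots\geq|\lambda_n|$.

\subsection{Statement of the theorems.}

Our assumption is that the in-degrees are uniformly integrable:
\begin{equation}\label{H}\tag{H}
\lim_{A\to\infty}\limsup_{n\to\infty}\frac1M\sum_vd_v^-\one_{\{d_v^->A\}}=0 .
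\end{equation}
This covers all bounded degree sequences, and also power laws with finite mean. Out-degree $1$ and in-degree $0$ are allowed.

Let $D$ be the out-degree of the vertex carrying a uniform tail, and set
\begin{equation}\label{eq:rho}
\phi(\alpha)=\E[D^{1-\alpha}]=\frac1M\sum_vd_v^-(d_v^+)^{1-\alpha},\qquad
\rho=\phi(2)^{1/2},\qquad \rs=\min_{1\leq\alpha\leq2}\phi(\alpha)^{1/\alpha}.
\end{equation}
A \emph{cycle} $\gamma$ of $G$ is a set of edges forming a directed closed path through distinct vertices; loops are cycles. Its length is $|\gamma|$ and its \emph{weight} is $w(\gamma)=\prod_{v\in\gamma}1/d_v^+$. Let $\mathrm{Cyc}(G)$ be the multiset to which each cycle contributes the $|\gamma|$ complex solutions of $z^{|\gamma|}=w(\gamma)$. Let $\kappa_1\geq\kappa_2\geq\cdots$ be the moduli of its elements, followed by zeros. In particular $\kappa_1=\max_\gamma w(\gamma)^{1/|\gamma|}$.

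\begin{theorem}\label{thm:main}
Assume \eqref{H}. For every fixed $j\geq1$,
\[
|\lambda_{j+1}|-\max\{\rs,\kappa_j\}\longrightarrow0\qquad\text{in probability.}
\]
In particular $|\lambda_2|=\max\{\rs,\kappa_1\}+o(1)$ in probability.
\end{theorem}

The part of the spectrum outside the circle of radius $\rs$ can be described under weaker assumptions, and on the scale $\rs$. Write $\Delta^-=\max_vd_v^-$.

\begin{theorem}\label{thm:out}
\textup{(i)} For every degree sequence and every $r>\rs$,
\[
\E\prod_{i\geq2}\max\{1,|\lambda_i|/r\}\leq(1-\rs/r)^{-2}.
\]
\textup{(ii)} Assume that $\Delta^-/M=o(\rs^\ell)$ for every fixed $\ell$. This is the case under \eqref{H}, and also when all degrees are $n^{o(1)}$. Then, for every continuous $\varphi$ with compact support in $\{|z|>1\}$ and every fixed $j\geq1$, in probability,
\[
\sum_{i\geq2}\varphi(\lambda_i/\rs)-\sum_{\mu\in\mathrm{Cyc}(G)}\varphi(\mu/\rs)\longrightarrow0,
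\qquad\frac{\max\{\rs,|\lambda_{j+1}|\}}{\max\{\rs,\kappa_j\}}\longrightarrow1 .
\]
\end{theorem}

\begin{rem}\label{rem:rho}
Let $\delta=\min_vd_v^+$. We always have $\rho^2\leq\rs\leq\rho$ and $\kappa_1\leq1/\delta$. If $\delta\rho\geq1$, then $\phi(\alpha)\geq\delta^{2-\alpha}\rho^2\geq\rho^\alpha$ on $[1,2]$, so that $\rs=\rho\geq\kappa_1$. In general, the derivative of $\alpha^{-1}\log\phi$ has the sign of $\alpha\phi'/\phi-\log\phi$, which is nondecreasing because $\log\phi$ is convex. Evaluating at $\alpha=2$ gives
\[
\rs<\rho\quad\Longleftrightarrow\quad\E[D^{-1}\log D]<\rho^2\log(1/\rho).
\]
\end{rem}

Some restriction on the in-degrees is needed in Theorem \ref{thm:main}. If one vertex of out-degree $2$ carries all the tails, then $P$ has rank one while $\rs=2^{-1/2}$.

\subsection{The limit law and the failure of the second-moment radius.}

Suppose that $D$ converges in law to a finite variable $D_\infty$, and let $p_k=\Pp(D_\infty=k)$. Then $\rs$ converges to $\ri=\min_{1\leq\alpha\leq2}\E[D_\infty^{1-\alpha}]^{1/\alpha}>0$. With $D_1,D_2,\dots$ independent copies of $D_\infty$, define
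\[
\Lambda(r)=\sum_{\ell\geq1}\frac1\ell\,\E\big[D_1\cdots D_\ell\,\one_{\{D_1\cdots D_\ell<r^{-\ell}\}}\big].
\]

\begin{corol}\label{cor:law}
Assume \eqref{H} and that $D$ converges in law. Then $|\lambda_2|$ converges in law to the variable $\zeta\geq\ri$ such that
\[
\Pp(\zeta\leq r)=e^{-\Lambda(r)}\geq1-\ri/r\qquad(r>\ri).
\]
\end{corol}

Thus the spectral gap has a deterministic limit exactly when $\ri\min\{k:p_k>0\}\geq1$.

\begin{exa}\label{ex}
Take $d_v^+=d_v^-\in\{2,d\}$, with an asymptotic proportion $p$ of the tails on vertices of degree $2$. Then $\lim\rho\geq\sqrt{p/2}$, whereas $\ri\leq(p+d^{1-\alpha})^{1/\alpha}$ for each $\alpha\in[1,2]$. Choosing $\alpha>1$ close to $1$ and then $d$ large, we get $\ri\leq2p$. Since $p$ may be small, Corollary \ref{cor:law} shows that for every $\eps>0$ there are bounded degree sequences, with all degrees at least $2$, such that
\[
\liminf_{n\to\infty}\Pp(|\lambda_2|\leq\eps\rho)\geq1-\eps .
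\]
So the lower bound $|\lambda_2|\geq\rho-o(1)$ is false in general.
\end{exa}

\subsection{Background and related work.}

\subsubsection*{The second eigenvalue of this model.}
Coste \cite{Cos21} proved that $|\lambda_2|\leq\max\{\rho,1/\delta\}+o(1)$ with high probability, when all degrees lie between $\delta\geq2$ and a constant, and asked whether this is optimal. Bordenave and Zhu \cite{BZ26} recently proved that $|\lambda_2|\geq(1-o(1))\rho$ when $\delta\geq2$, $\delta\rho\geq1$ and the degrees do not grow too fast. They use a central limit theorem for high traces of $P$. For bounded degrees, these two works settle the case $\delta\rho\geq1$.

Theorem \ref{thm:main} removes this condition and so answers Coste's question for every degree sequence he considered. Both $\rho$ and $1/\delta$ have to be replaced. We do not recover the rate of convergence in \cite{BZ26}, nor its lower bound for sequences violating \eqref{H}. On the other hand, Theorem \ref{thm:out} and Remark \ref{rem:rho} provide the matching upper bound in the whole range of \cite{BZ26}, including growing degrees.

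\subsubsection*{Lower bounds from the empirical spectrum.}
For regular digraphs, the lower bound also follows from the oriented Kesten--McKay law, proved by He and Huang \cite{HH26}. For the adjacency matrix of sparse Erd\H{o}s--R\'enyi digraphs, Coste and Zhu \cite{CZ26} located the edge of the limiting measure of \cite{SSS23} through a recursion on trees. Our proof needs neither a limiting measure nor a bound on small singular values.

\subsubsection*{Origin of the methods.}
Bounding the spectral radius through the characteristic polynomial seen from infinity is an idea of Bordenave, Chafa\"i and Garc\'ia-Zelada \cite{BCG22}. It was brought to sparse digraphs in \cite{Cos23,CLZ24}, where short cycles already govern the limit. Jensen's formula is used to count outliers in \cite{MR25}. The irreducibility of exterior powers is used to average characteristic polynomials in \cite{HPS18}. As in \cite{BZ26}, our lower bound starts from the fact that a sum over the eigenvalues has only $n$ terms. Resampling the boundary of a ball comes from \cite{BHY19}. The minimum in \eqref{eq:rho} is the freezing transition of branching random walks \cite{Big77,DS88}, and Section \ref{sec:leaves} is a finite version of the non-existence of fixed points for a smoothing transform \cite{DL83}.

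\medskip
We leave two questions open.
\begin{enumerate}
\item Theorems \ref{thm:main} and \ref{thm:out}(i) show that the number of eigenvalues near the circle of radius $\rs$ diverges. Is it of order $n$?
\item Is $|\lambda_2|\geq(1-o(1))\rs$ whenever all degrees are $n^{o(1)}$?
\end{enumerate}

\subsection{Conventions.}
An event holds \emph{with high probability} if its probability tends to $1$. Deterministic inequalities involving $M$ are meant for $n$ large. We write $\one$ for the all-ones vector, $(M)_\ell=M(M-1)\cdots(M-\ell+1)$, and $\wedge^kT$ for the matrix of $k\times k$ minors of a matrix $T$. The exponent $\alpha_\star$ is a minimiser in \eqref{eq:rho}. The letter $\tau$ denotes a uniform transposition of two heads, independent of $\sigma$. Passing from $\sigma$ to $\sigma\tau$ is a \emph{switching}.

\section{Proof of the main theorem.}

\subsection{Outline.}
We study the polynomial $F_\sigma(z)=\prod_{i\geq2}(1-\lambda_iz)$. Its coefficients are linear forms in the minors of a centered permutation matrix. Such forms are easy to bound in $L^1$ and in $L^2$, and interpolation produces $\rs$. It follows that $F_\sigma$ is tight in the disc of radius $1/\rs$, where its zeros can be read from the short cycles.

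For the lower bound, suppose that with positive probability $F_\sigma$ has boundedly many zeros in a larger disc. Inside the radius $1/\rs$, a switching changes $F_\sigma$ by about $M^{-1/2}$ at most. The lack of zeros lets us continue this insensitivity slightly beyond that radius. The main difficulty is that having few zeros need not survive a switching. We use a weaker property, called tameness, which does survive, because it is essentially the sign of a polynomial of bounded degree in the switchings.

Insensitivity means that the entries of the resolvent are small. A column of the resolvent is then hardly affected when we shuffle the edges leaving a finite tree. Its value at the root is a weighted sum of its values at the leaves, and beyond the radius $1/\rs$ this sum is much larger than the value at a typical point. But the root is itself a typical point, which is a contradiction.

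\subsection{Definitions: the walk on half-edges.}
Let $\Sigma(e,f)=\one_{\{\sigma e=f\}}$ and $\underline\Sigma=\Sigma-M^{-1}\one\one^\top$. For a tail $f$ and a head $e$, let $Q(f,e)=1/d_v^+$ if both are carried by $v$, and $Q(f,e)=0$ otherwise. The stochastic matrix $X=\Sigma Q$ describes the walk on heads.

The matrix $Q$ factors through the vertex set as $Q_1Q_2$, with $P=Q_2\Sigma Q_1$. So $P$ and $X$ have the same nonzero eigenvalues. Moreover $\underline\Sigma Q$ kills $\one$ and acts as $X$ modulo $\one$. Therefore
\begin{equation}\label{eq:F}
F_\sigma(z)=\frac{\det(I-z\Sigma Q)}{1-z}=\det(I-z\underline\Sigma Q)=:\sum_{k<n}c_k(\sigma)z^k .
\end{equation}

\subsection{Proof of the main theorem.}
There are two main estimates.

\begin{prop}\label{prop:mom}
For every degree sequence and every $k$,
\[
\E|c_k(\sigma)|\leq(k+1)\rs^k,\qquad\E|c_k(\sigma\tau)-c_k(\sigma)|\leq4(k+1)^2M^{-1/2}\rs^k .
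\]
\end{prop}

\begin{prop}\label{prop:low}
Assume \eqref{H}. For all $j\geq0$ and $\eps>0$, $\Pp(|\lambda_{j+2}|\leq\rs-\eps)\to0$.
\end{prop}

By Jensen's formula, the product in Theorem \ref{thm:out}(i) is at most $\max_{|z|=1/r}|F_\sigma(z)|$. Its expectation is thus at most $\sum_k(k+1)(\rs/r)^k=(1-\rs/r)^{-2}$, which proves (i). Part (ii) is deduced from Proposition \ref{prop:mom} in Section \ref{sec:cyc}.

Now assume \eqref{H}. It clearly gives $\Delta^-=o(M)$. At most $M/A$ vertices have out-degree larger than $A$, so
\[
\Pp(D>A)\leq\frac BA+\frac1M\sum_vd_v^-\one_{\{d_v^->B\}}
\]
for all $A,B$. Hence $D$ is tight, $\rs\geq\rho^2$ is bounded below, and Theorem \ref{thm:out}(ii) applies. It gives $\max\{\rs,|\lambda_{j+1}|\}-\max\{\rs,\kappa_j\}\to0$ in probability. By Proposition \ref{prop:low}, the first maximum can be replaced by $|\lambda_{j+1}|$. This proves Theorem \ref{thm:main}.

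\subsection{Organisation of the paper.}
Section \ref{sec:mom} proves Proposition \ref{prop:mom}, and Section \ref{sec:cyc} proves Theorem \ref{thm:out}(ii) and Corollary \ref{cor:law}. Sections \ref{sec:strat}--\ref{sec:leaves} prove Proposition \ref{prop:low}. The algebraic tools are in Appendix \ref{app:alg}, and three elementary probabilistic lemmas are proved in Appendix \ref{app:prob}.

\section{Proof of Proposition \ref{prop:mom}.}\label{sec:mom}

\subsection{Linear forms in the minors.}
Here $I\subset E^+$ and $I'\subset E^-$ range over sets of size $k$.

\begin{lem}\label{lem:interp}
Let $1\leq k\leq M-1$ and $1\leq\alpha\leq2$. For all complex numbers $t_{II'}$,
\[
\E\Big|\sum_{I,I'}t_{II'}\det\underline\Sigma_{II'}\Big|^\alpha\leq(k+1)\binom Mk^{-1}\sum_{I,I'}|t_{II'}|^\alpha .
\]
\end{lem}

\begin{proof}
By the Riesz--Thorin theorem, it is enough to treat $\alpha=1$ and $\alpha=2$.

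If $\sigma(I)=I'$, which has probability $\binom Mk^{-1}$, then $|\det\underline\Sigma_{II'}|=1-k/M$. If $|\sigma(I)\cap I'|=k-1$, which has probability $k(M-k)\binom Mk^{-1}$, then $|\det\underline\Sigma_{II'}|=1/M$. In all other cases $\underline\Sigma_{II'}$ has rank less than $k$. So $\E|\det\underline\Sigma_{II'}|\leq(k+1)\binom Mk^{-1}$, which is the case $\alpha=1$.

For $\alpha=2$, the orthogonality relation \eqref{eq:schur} bounds the left side by $\binom{M-1}k^{-1}\sum|t_{II'}|^2$. Finally, $\binom Mk/\binom{M-1}k=M/(M-k)\leq k+1$.
\end{proof}

\subsection{The minors of $Q$.}
Let $e_k(\alpha)$ be the $k$-th elementary symmetric polynomial in the numbers $d_v^-(d_v^+)^{1-\alpha}$. Completing these $n$ numbers with $M-n$ zeros, Maclaurin's inequality gives
\begin{equation}\label{eq:mac}
e_k(\alpha)\leq\binom Mk\phi(\alpha)^k .
\end{equation}
By \eqref{eq:F} and the Cauchy--Binet formula, $c_k=(-1)^k\sum_{I,I'}\det Q_{I'I}\det\underline\Sigma_{II'}$. The minor $\det Q_{I'I}$ vanishes unless $I$ and $I'$ are carried by the same $k$ distinct vertices. In that case its modulus is the product of their inverse out-degrees. Thus $\sum_{I,I'}|\det Q_{I'I}|^\alpha=e_k(\alpha)$. For $\alpha=\alpha_\star$, Lemma \ref{lem:interp} and \eqref{eq:mac} give $\E|c_k|^\alpha\leq(k+1)\rs^{\alpha k}$. This implies the first bound.

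A switching changes only the minors for which $I$ contains one of the two switched heads. Given $\tau$, apply Lemma \ref{lem:interp} to the sum over these $I$, once for $\sigma$ and once for $\sigma\tau$. A fixed $I$ is involved with probability at most $2k/M$. Hence
\[
\E|c_k(\sigma\tau)-c_k(\sigma)|^\alpha\leq2^\alpha\,\frac{2k}M\,(k+1)\rs^{\alpha k},
\]
and the second bound follows because $1\leq\alpha\leq2$. \qed

\section{Short cycles and outliers.}\label{sec:cyc}

\subsection{Counting cycles.}
Call \emph{tangle} a subgraph of $G$ that has more edges than vertices and in which every vertex has an incoming edge. Its weight is the product, over its edges, of the inverse out-degree in $G$ of the starting vertex.

\begin{lem}\label{lem:cyc}
\textup{(a)} For all $\ell$ and $\alpha$, $\E\sum_{|\gamma|=\ell}w(\gamma)^\alpha\leq\phi(\alpha)^\ell/\ell$. For fixed $\ell$, $\E\sum_{|\gamma|=\ell}w(\gamma)=1/\ell+O(\Delta^-/M)$.

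\textup{(b)} For fixed $\ell$, the expected total weight of the tangles with at most $\ell$ edges is $O(\Delta^-/M)$.

\textup{(c)} Assume \eqref{H} and that $D$ converges in law. Let $\mathcal S$ be a finite set of finite sequences of positive integers, stable under rotation. The number of cycles whose sequence of out-degrees is in $\mathcal S$ is asymptotically Poisson with mean $\sum_{(k_1,\dots,k_\ell)\in\mathcal S}\ell^{-1}\prod_ik_ip_{k_i}$.
\end{lem}

\begin{proof}
(a) The first expectation equals $(\ell-1)!\,e_\ell(\alpha)/(M)_\ell$, and \eqref{eq:mac} applies. For the second, note that $\ell!\,e_\ell(1)\geq(M-\ell\Delta^-)^\ell$ if $\ell\Delta^-\leq M$.

(b) Fix an abstract shape with $s$ vertices, $a>s$ edges, out-degrees $o_u$ and in-degrees $i_u\geq1$. If $u$ is placed at the vertex $v$, its half-edges can be chosen in at most $(d_v^+)^{o_u}(d_v^-)^{i_u}$ ways, and it contributes $(d_v^+)^{-o_u}$ to the weight. So the expected weight of the copies of this shape is at most
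\[
\frac1{(M)_a}\prod_u\sum_v(d_v^-)^{i_u}\leq\frac{M^s(\Delta^-)^{a-s}}{(M)_a}=O(\Delta^-/M).
\]

(c) Consider the factorial moments. Since $\Delta^-=o(M)$ and the relevant out-degrees are bounded, tuples of vertex-disjoint cycles contribute the corresponding power of the stated mean, up to $o(1)$. The union of any other tuple of distinct cycles is a tangle of bounded size whose weight is bounded below. These tuples contribute $o(1)$ by (b).
\end{proof}

\subsection{Proof of Theorem \ref{thm:out}(ii).}
Take $\alpha=\alpha_\star$ and put $A_\ell=\sum_{|\gamma|=\ell}w(\gamma)-1/\ell$. We first show that, for fixed $\ell$,
\begin{equation}\label{eq:Al}
\E|A_\ell|\leq(3+o(1))\rs^\ell .
\end{equation}
Let $t=\rs^\ell$. By Lemma \ref{lem:cyc}(a), the cycles of length $\ell$ with $w(\gamma)>t$ have expected total weight at most $t^{1-\alpha}t^\alpha=t$. Let $T$ be the total weight of the other cycles of length $\ell$. In $\E T^2$, the diagonal terms contribute at most $t^{2-\alpha}t^\alpha=t^2$. Vertex-disjoint pairs contribute at most $(\E T)^2(M)_\ell^2/(M)_{2\ell}=(\E T)^2+O(1/M)$. The remaining pairs contribute $O(\Delta^-/M)$ by Lemma \ref{lem:cyc}(b). So $\operatorname{Var}T\leq(1+o(1))t^2$. As $\E A_\ell=o(t)$, we get \eqref{eq:Al}.

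Choose $L_n\to\infty$ such that $\E|A_\ell|\leq4\rs^\ell$ for all $\ell\leq L_n$. With $x_\gamma=w(\gamma)(z/\rs)^{|\gamma|}$, define
\[
\widehat F(z)=F_\sigma(z/\rs),\qquad
\Xi(z)=\exp\Big(-\sum_{\ell\leq L_n}A_\ell(z/\rs)^\ell\Big)\prod_\gamma(1-x_\gamma)e^{x_\gamma},
\]
where the product is over all cycles of $G$. The zeros of $\Xi$ are the numbers $\rs/\mu$, $\mu\in\mathrm{Cyc}(G)$.

We have $|(1-x)e^x|\leq\exp(\min\{|x|^2/2,2|x|\})\leq\exp(2|x|^\alpha)$. By Lemma \ref{lem:cyc}(a), $\E\sum_\gamma|x_\gamma|^\alpha\leq(1-|z|)^{-1}$ for $|z|<1$. So the maximum of $|\Xi|$ on each disc of radius less than $1$ is tight. The same holds for $\widehat F$ by Proposition \ref{prop:mom}. By Montel's theorem, both are tight as random holomorphic functions on the unit disc.

A closed walk either winds around a cycle or spans a tangle. In the second case its weight is at most that of the tangle. Hence, for fixed $\ell$,
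\[
\E\Big|\tr P^\ell-\sum_{\gamma:\ |\gamma|\text{ divides }\ell}|\gamma|\,w(\gamma)^{\ell/|\gamma|}\Big|=O(\Delta^-/M)=o(\rs^\ell).
\]
Since $\log F_\sigma=-\sum_\ell(\tr P^\ell-1)z^\ell/\ell$, this says that each Taylor coefficient of $\log\widehat F-\log\Xi$ tends to $0$ in probability. Every subsequential limit in law of $(\widehat F,\Xi)$ therefore has the form $(\Phi,\Phi)$, with $\Phi(0)=1$.

Consider the functional $f\mapsto\sum_{f(z)=0}\varphi(1/z)$, and the functional giving the $j$-th smallest modulus of a zero of $f$ in the unit disc ($1$ if there is none). By Hurwitz's theorem both are continuous at $\Phi$, and the second is positive there. The two claims follow. \qed

\subsection{Proof of Corollary \ref{cor:law}.}
Fix $r>\ri$. By Lemma \ref{lem:cyc}(a) with $\alpha=\alpha_\star$, the expected number of cycles of length $\ell$ with $w(\gamma)>r^\ell$ is at most $(\rs/r)^\ell/\ell$. So long cycles are negligible, and $\Lambda(r)\leq-\log(1-\ri/r)$. Lemma \ref{lem:cyc}(c) applies to the cycles of bounded length and gives $\Pp(\kappa_1\leq r)\to e^{-\Lambda(r)}$. We conclude with Theorem \ref{thm:main}. \qed

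\section{Strategy and definitions for the proof of Proposition \ref{prop:low}.}\label{sec:strat}

\subsection{Reduction.}
Suppose that the proposition fails for some $j$. We pass to a subsequence along which $D$ converges in law and, for some $R>1/\ri$, the probability that $|\lambda_{j+2}|\leq1/R$ is bounded below.

Suppose first that $p_1=1$. By Lemma \ref{lem:cyc}(c) and the divergence of $\sum1/\ell$, with high probability there is a cycle of length at least $j+2$ all of whose vertices have out-degree $1$. It is a closed class for the walk, so $|\lambda_{j+2}|=1$, a contradiction. From now on $p_1<1$.

Let $\|\cdot\|_\DD$ be the supremum norm on $\DD=\{|z|\leq(1-1/\log M)/\rs\}$. This disc eventually contains every fixed disc of radius less than $1/\ri$. Proposition \ref{prop:mom} gives
\begin{equation}\label{eq:DD}
\E\|F_\sigma\|_\DD\leq(\log M)^2,\qquad\E\|F_{\sigma\tau}-F_\sigma\|_\DD\leq8M^{-1/2}(\log M)^3 .
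\end{equation}
Hence the set of matchings
\[
\cE=\{\sigma:|\lambda_{j+2}|\leq1/R,\ \|F_\sigma\|_\DD\leq(\log M)^3\}
\]
has probability at least some $\eps_0>0$. For $\sigma\in\cE$ we write $F_\sigma=q_\sigma Z_\sigma$, where $q_\sigma=\prod_{i=2}^{j+1}(1-\lambda_iz)$. The polynomial $Z_\sigma$ has no zero in $\{|z|<R\}$.

\subsection{Comparing the zero-free parts.}

\begin{lem}\label{lem:Z}
\textup{(a)} For fixed $r<1/\ri$, we have $|Z_\sigma(z)|^{\pm1}\leq M^{o(1)}$, uniformly in $\sigma\in\cE$ and $|z|\leq r$.

\textup{(b)} There are constants $R_2>1/\ri$ and $C_0\geq1$ with the following property. If $\sigma_1,\sigma_2\in\cE$ and $\|F_{\sigma_1}-F_{\sigma_2}\|_\DD\leq M^{-1/3}$, then the Taylor coefficients $x_\ell$ of $Z_{\sigma_2}/Z_{\sigma_1}$ satisfy $\sum_\ell|x_\ell|R_2^\ell\leq C_0$.
\end{lem}

\begin{proof}
The polynomials $q_\sigma$ and their derivatives are bounded on $\{|z|\leq R\}$. Any fixed interval of radii contains the radius of a circle on which two given $q_\sigma$ are bounded below by a constant, since they have at most $2j$ linear factors in total.

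(a) Take such a circle, with radius in a fixed compact subinterval of $(r,1/\ri)$. On it, and therefore inside it, $|Z_\sigma|\leq C(\log M)^3$. Harnack's inequality for the nonnegative harmonic function $\log(C(\log M)^3/|Z_\sigma|)$, together with $Z_\sigma(0)=1$, gives the lower bound.

(b) Write $F_i,q_i,Z_i$ for the objects attached to $\sigma_i$, and let $h=\log(Z_2/Z_1)$, with $h(0)=0$. The function
\[
g=\frac{F_2'F_1-F_1'F_2}{Z_1Z_2}=q_1q_2h'+q_1q_2'-q_1'q_2
\]
is holomorphic in $\{|z|<R\}$. By the first expression, part (a) and Cauchy's estimates, $|g|\leq M^{-1/3+o(1)}$ on $\{|z|\leq r\}$ for each fixed $r<1/\ri$. Fix $R'\in(1/\ri,R)$. Since $|Z_i'/Z_i|\leq n/(R-R')$ on $\{|z|\leq R'\}$, the second expression gives $g=O(M)$ there.

By the three circles theorem, $|g|\leq1$ on the disc of radius $R''=r^{4/5}R'^{1/5}$. We choose $r$ so that $R''>1/\ri$, and then $R_2\in(1/\ri,R'')$. Take a circle with radius in $[(R_2+R'')/2,R'']$ on which $|q_1q_2|$ is bounded below. Then $h'$ is bounded on this circle, so $h'$, $h$ and $e^h$ are bounded inside it. Cauchy's estimates finish the proof.
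\end{proof}

We fix radii $R_0,R_1$ such that
\begin{equation}\label{eq:radii}
1\leq1/\ri<R_0<R_1<(R_2/\ri)^{1/2}<R_2 .
\end{equation}

\subsection{The resolvent and truncated norms.}
Let $\sG_\sigma=zQ(I-z\Sigma Q)^{-1}$. This is a matrix of formal power series, with rows indexed by tails and columns by heads. It satisfies
\begin{equation}\label{eq:rec}
\sG_\sigma=zQ+zQ\Sigma\,\sG_\sigma,\qquad\sG_\sigma(\sigma a,b)=\sum_{\ell\geq1}X^\ell(a,b)z^\ell .
\end{equation}
The eigenvalue $1$ is removed by taking double differences:
\[
\Gamma_\sigma(f,f';b,b')=\sG_\sigma(f,b)-\sG_\sigma(f,b')-\sG_\sigma(f',b)+\sG_\sigma(f',b').
\]
These are not too degenerate, as shown in Appendix \ref{app:vis}.

\begin{lem}\label{lem:vis}
There are $C_1,\eta>0$ with the following property. Call a series \emph{visible} if it has a coefficient of index at most $C_1\log M$ and modulus at least $M^{-C_1}$. If $g,g',b,b'$ are independent uniform heads, independent of $\sigma$, then with probability at least $3\eta$ we have $\sigma\in\cE$ and $\Gamma_\sigma(\sigma g,\sigma g';b,b')$ is visible.
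\end{lem}

We fix an integer $K=O(\log M)$ such that
\begin{equation}\label{eq:K}
K\geq C_1\log M,\qquad(R_0/R_1)^K\leq M^{-C_1-4}.
\end{equation}
For a series $x=\sum_\ell x_\ell z^\ell$ we set
\[
\|x\|_r=\sum_{\ell\leq K}|x_\ell|r^\ell,\qquad|x|_r=\Big(\sum_{\ell\leq K}|x_\ell|^2r^{2\ell}\Big)^{1/2}.
\]
These are norms on series modulo $z^{K+1}$, increasing in $r$. The second is a Hilbert norm, and $|xy|_r\leq\|x\|_r|y|_r$.

\subsection{Resampling a set of edges.}
Let $S$ be a set of $k\geq2$ heads. The \emph{coset} $\cC$ of $(\sigma,S)$ is the set of the $k!$ matchings that agree with $\sigma$ outside $S$. They all send $S$ to the same set $S'$. Let $\bar F$ be the average of $F_\sigma$ over $\cC$. For $\sigma\in\cC$, put
\[
\Theta_\sigma=\Sigma_{SS'}-k^{-1}\one\one^\top,\qquad H_\sigma=\Pi\,(\sG_\sigma)_{S'S}\,\Pi,
\]
where $\Pi=I-k^{-1}\one\one^\top$. The next lemma is proved in Appendix \ref{app:alg}.

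\begin{lem}\label{lem:coset}
There is an $S'\times S$ matrix $H$ of power series, depending only on $S$ and $\cC$, with zero row and column sums, such that for all $\sigma\in\cC$
\begin{equation}\label{eq:coset}
F_\sigma=\bar F\sum_{i\geq0}(-1)^i\tr(\wedge^i\Theta_\sigma\wedge^iH),\qquad H_\sigma=H+H\Theta_\sigma H_\sigma .
\end{equation}
Each entry of $\bar FH$ and of $F_\sigma H_\sigma$ is a linear combination of the differences $F_{\sigma'}-F_{\sigma''}$, $\sigma',\sigma''\in\cC$, with scalar coefficients bounded in terms of $k$.
\end{lem}

Consider now a random set $S$ of bounded size with a marked element $b$, defined on an event $\Omega$. We call it \emph{admissible} if the following two conditions hold.
\begin{enumerate}
\item[(S1)] Given $\Omega$, $S$, $b$ and the coset $\cC$, the matching $\sigma$ is uniform on $\cC$.
\item[(S2)] $\Pp(\Omega,\ b=e,\ e'\in S\mid\sigma)=O(M^{-2})$, uniformly in $\sigma$ and in heads $e\neq e'$.
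\end{enumerate}
A coset is \emph{narrow} if $\|F_{\sigma'}-F_{\sigma''}\|_\DD\leq M^{-2/5}$ for all its elements $\sigma',\sigma''$.

\begin{lem}\label{lem:transfer}
Let $S$ be admissible, and let $\mathcal B$ be a set of pairs such that $\Pp((\sigma,\tau)\in\mathcal B)\to0$. With high probability, if $\Omega$ holds then $(\sigma',(b\,a))\notin\mathcal B$ for all $\sigma'\in\cC$ and all $a\in S\setminus\{b\}$. In particular, with high probability, if $\Omega$ holds then $\cC$ is narrow.
\end{lem}

\begin{proof}
For $\sigma'=\sigma$, the failure probability is $O(\Pp((\sigma,\tau)\in\mathcal B))$ by (S2). By (S1), allowing every $\sigma'\in\cC$ multiplies it by at most $(\max|S|)!$. Any two elements of $\cC$ are joined by at most $2|S|$ transpositions of the form $(b\,a)$. The last claim thus follows from \eqref{eq:DD}, with $\mathcal B=\{\|F_{\sigma\tau}-F_\sigma\|_\DD>M^{-9/20}\}$.
\end{proof}

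\section{Tame matchings.}\label{sec:tame}

\begin{defin}
Let $s\geq1$ be an integer. A matching $\sigma$ is \emph{$s$-tame} if there is $\sigma_0\in\cE$, called a \emph{witness}, such that
\[
\|F_\sigma-F_{\sigma_0}\|_\DD\leq(\log M)^sM^{-2/5},\qquad|F_\sigma/Z_{\sigma_0}|_{R_2}\leq(\log M)^s .
\]
\end{defin}

Every element of $\cE$ is $1$-tame, and $s$-tame implies $(s+1)$-tame. To show that tameness survives a switching, we use the following bound on the average sensitivity of polynomial threshold functions.

\begin{theorem}[\cite{DRST14,HKM14}]\label{thm:ptf}
Let $p$ be a real polynomial of degree at most $\nu$ on $\{-1,1\}^m$. Let $\xi\in\{-1,1\}^m$ and $i\in\{1,\dots,m\}$ be independent and uniform, and let $\xi^i$ be $\xi$ with its $i$-th coordinate flipped. Then $\Pp(p(\xi)\geq0>p(\xi^i))\leq C_\nu m^{-2^{-\nu}}$, where $C_\nu$ depends only on $\nu$.
\end{theorem}

\begin{prop}\label{prop:tame}
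For fixed $s$, $\Pp(\sigma\text{ is $s$-tame and }\sigma\tau\text{ is not $(s+1)$-tame})\to0$.
\end{prop}

\begin{proof}
Fix $m$. Draw $m$ disjoint pairs of heads uniformly and independently of $\sigma$, and let $S$ be their union. For $\xi\in\{-1,1\}^m$, let $\sigma_\xi$ be obtained from $\sigma$ by switching the pairs $i$ with $\xi_i=-1$. For uniform $\xi$ and $i$, the pair $(\sigma_\xi,\sigma_{\xi^i})$ has the law of $(\sigma,\sigma\tau)$. The set $S$ is admissible, so its coset is narrow with high probability.

Condition on $\sigma$ and on the pairs, with a narrow coset. We may assume that some $\sigma_\xi$ is $s$-tame, and we fix a witness $\sigma_0$ for it. Then every $\sigma'\in\cC$ satisfies
\begin{equation}\label{eq:close}
\|F_{\sigma'}-F_{\sigma_0}\|_\DD\leq(\log M)^{s+1}M^{-2/5}.
\end{equation}

\emph{Approximation by a polynomial of bounded degree.} On $\{|z|\leq1/2\}$ we have $|q_{\sigma_0}|\geq2^{-j}$. By Lemma \ref{lem:Z}(a) and \eqref{eq:close}, it follows that $|\bar F|\geq M^{-o(1)}$ and $\bar F/Z_{\sigma_0}=O(1)$ on this disc. By narrowness and Lemma \ref{lem:coset}, the entries of $H$ are holomorphic and bounded by $M^{-1/3}$ there.

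Divide the first identity of \eqref{eq:coset}, for $\sigma_\xi$, by $Z_{\sigma_0}$, and let $p(\xi)$ be the sum of the terms with $i\leq\nu$. Each entry of $\Theta_{\sigma_\xi}$ is affine in $\xi$, so $p$ is a polynomial in $\xi$ of degree at most $\nu$. The other terms are $O_m(M^{-\nu/3})$ on $\{|z|\leq1/2\}$. By Parseval's identity,
\[
|F_{\sigma_\xi}/Z_{\sigma_0}-p(\xi)|_{R_2}\leq(2R_2)^K\,O_m(M^{-\nu/3})\leq1
\]
for $n$ large, provided that the constant $\nu$ is large enough. As $K=O(\log M)$, we can choose $\nu$ independently of $m$.

\emph{Separation by a threshold.} Let $t=C_0(\log M)^s+1$. If $\sigma_\xi$ is $s$-tame, then Lemma \ref{lem:Z}(b) applies to its witness and $\sigma_0$. This gives $|F_{\sigma_\xi}/Z_{\sigma_0}|_{R_2}\leq C_0(\log M)^s$, so $|p(\xi)|_{R_2}\leq t$. Conversely, if $|p(\xi)|_{R_2}\leq t$, then by \eqref{eq:close} the matching $\sigma_\xi$ is $(s+1)$-tame with witness $\sigma_0$.

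Apply Theorem \ref{thm:ptf} to $t^2-|p(\xi)|_{R_2}^2$, which has degree at most $2\nu$. The probability in the statement is at most $C_{2\nu}m^{-4^{-\nu}}+o(1)$. Now let $m\to\infty$.
\end{proof}

\section{Resampling the leaves of a tree.}\label{sec:leaves}

We need two more lemmas, proved in Appendix \ref{app:prob}. The first is the place where the value of $\rs$ is seen to be sharp.

\begin{lem}\label{lem:brw}
In a Galton--Watson tree with offspring law $(p_k)$, let $w_u$ be the product of the inverse offspring numbers of the strict ancestors of $u$. Let $W_L$ be the sum of $\min\{1,R_0^{2L}w_u^2\}$ over generation $L$. For all $W,\eps>0$, there is $L\geq1$ such that $\Pp(W_L\geq W)\geq1-\eps$.
\end{lem}

\begin{lem}\label{lem:sample}
Let $S$ be the disjoint union of pairs $\{a_u,h_u\}_{u\leq N}$, $\{g_i,g_i'\}_{i\leq J}$ and $\{b,b'\}$, and let $\sigma:S\to S'$ be a uniform bijection. Let $y$ map $S'$ into a Hilbert space, with an image of diameter $Y>0$. Let $A\geq1$, and let $t_u$ be nonzero reals such that the numbers $\omega_u=\min\{1,t_u^2\}$ satisfy $\sum_u\omega_u\geq8J(A+1)$. With probability at least $1/50$, the vector $x=\sum_ut_uy(\sigma a_u)$ satisfies
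\[
|x|\geq\frac{\sqrt A}4\max_i|y(\sigma g_i)-y(\sigma g_i')|\qquad\text{and}\qquad|x|\geq\frac Y8\min_u\sqrt{\omega_u}.
\]
\end{lem}

\subsection{Choice of the resampled edges.}
Fix an integer $J>50/\eta$, and put $A=64C_0^4$. Independently of $\sigma$ and of each other, draw uniform tails $f_0,f_0'$ and uniform heads $b,b'$, $(g_i,g_i')_{i\leq J}$ and $h_1,h_2,\dots$ We call these the \emph{data}. Set
\[
U=\Gamma_\sigma(f_0,f_0';b,b'),\qquad V_i=\Gamma_\sigma(\sigma g_i,\sigma g_i';b,b').
\]
Given $(\sigma,b,b')$, the series $U,V_1,\dots,V_J$ are independent and identically distributed.

We explore $G$ forward from $f_0$ and from $f_0'$. The heads at the vertex of the starting tail form generation $1$. For $\ell<L$, we reveal $\sigma$ on generation $\ell$, and the heads at the vertices reached form generation $\ell+1$. Let $a_1,\dots,a_N$ be the heads of generation $L$ in the two explorations; $\sigma$ is not revealed on them. Let $w_u$ be the product of the inverse out-degrees of the $L$ vertices leading to $a_u$. Let $\epsilon_u=1$ in the first exploration and $\epsilon_u=-1$ in the second, and put $t_u=\epsilon_uR_0^Lw_u$. Let $\Omega$ be the event that:
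\begin{itemize}
\item the vertices met are all distinct, and their in- and out-degrees are at most $B$;
\item the heads $b,b',g_i,g_i',h_1,\dots,h_N$ are distinct and are not carried by these vertices;
\item $\sum_u\min\{1,t_u^2\}\geq8J(A+1)$.
\end{itemize}
Each revealed tail is uniform among the unmatched ones. So by \eqref{H}, for fixed $L$ the degrees met are tight, collisions have probability $o(1)$, and the two explorations converge to Galton--Watson trees with offspring law $(p_k)$. By Lemma \ref{lem:brw}, we can fix $L$ and then $B$ so that $\Pp(\Omega)\geq1-\eta$ for $n$ large.

On $\Omega$, let $S$ consist of the heads $a_u,h_u$ ($u\leq N$), $g_i,g_i'$ ($i\leq J$) and $b,b'$. Its size is at most $k_0=4B^L+2J+2$. The explorations do not use the values of $\sigma$ on $S$. Hence (S1) holds, even after conditioning on the data. For fixed $\sigma$, a given head is reached in generation $L$, through vertices of in-degree at most $B$, from at most $B^L$ tails. This gives (S2), so $S$ is admissible.

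Let $s=2k_0+1$. Let $\cG$ be the event that $\Omega$ holds and that
\begin{itemize}
\item $\cC$ is narrow and all its elements are $s$-tame;
\item $\cC$ contains a matching $\sigma_1\in\cE$ for which $V_1$ is visible.
\end{itemize}
By Lemma \ref{lem:transfer} and Proposition \ref{prop:tame}, with high probability the first item holds as soon as $\Omega$ holds and $\sigma\in\cE$. With Lemma \ref{lem:vis}, we get $\Pp(\cG)\geq\eta$ for $n$ large.

The event $\cG$ depends only on the data and on $\cC$. We condition on these and assume that $\cG$ holds, so that $\sigma$ is uniform on $\cC$. We fix $\sigma_1$ as above and write $q=q_{\sigma_1}$ and $Z=Z_{\sigma_1}$. All estimates below are uniform on $\cG$ and over $\sigma\in\cC$.

\subsection{The resolvent hardly depends on the resampling.}
Lemma \ref{lem:Z}(b) applies to $\sigma_1$ and to any witness of any $\sigma\in\cC$. Hence $|F_\sigma/Z|_{R_2}\leq M^{o(1)}$. By narrowness and Lemma \ref{lem:Z}(a), we also have $|F_\sigma/Z-q|\leq M^{-1/3}$ on $\{|z|\leq r\}$, for each fixed $r<1/\ri$. For $\ell\leq K$, the $\ell$-th coefficient of $F_\sigma/Z-q$ is therefore at most
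\[
\min\{M^{-1/3}r^{-\ell},M^{o(1)}R_2^{-\ell}\}\leq M^{-1/6+o(1)}(rR_2)^{-\ell/2}.
\]
By \eqref{eq:radii} we can take $r$ with $rR_2>R_1^2$. This gives
\begin{equation}\label{eq:ins}
\|F_\sigma/Z-q\|_{R_1}\leq M^{-1/7},\qquad\|\bar F/Z-q\|_{R_1}\leq M^{-1/7}.
\end{equation}
By Lemma \ref{lem:coset}, the entries of $\bar FH/Z$ and $F_\sigma H_\sigma/Z$ have $\|\cdot\|_{R_1}$-norm $O(M^{-1/7})$.

For $f\in S'$, define
\[
y(f)=\frac{\bar F}Z\big(H(f,b)-H(f,b')\big),\qquad y_\sigma(f)=\frac{F_\sigma}Z\big(H_\sigma(f,b)-H_\sigma(f,b')\big).
\]
The function $y$ does not depend on $\sigma\in\cC$. Let $Y$ be the diameter of its image for $|\cdot|_{R_0}$. Since $\sum_fy(f)=0$, we have $|y(f)|_{R_0}\leq Y$ for all $f$.

\begin{lem}\label{lem:y}
We have $Y\geq M^{-C_1-2}$ and $\max_f|y_\sigma(f)-y(f)|_{R_0}=o(Y)$.
\end{lem}

\begin{proof}
Let $\theta$ denote the maximum. Multiplying the second identity of \eqref{eq:coset} by $\bar FF_\sigma/Z^2$ and rearranging, we obtain
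\[
q\,(y_\sigma-y)=(q-\bar F/Z)\,y_\sigma+(F_\sigma/Z-q)\,y+(\bar FH/Z)\,\Theta_\sigma y_\sigma .
\]
Each entry on the right has $|\cdot|_{R_0}$-norm $O(M^{-1/7})(Y+\theta)$. The entries of $y_\sigma-y$ have $\|\cdot\|_{R_1}$-norm at most $1$, so Lemma \ref{lem:div} lets us divide by $q$. Using \eqref{eq:K}, we find
\[
\theta\leq M^{o(1)}\big(M^{-1/7}(Y+\theta)+M^{-C_1-4}\big),\qquad\text{hence}\qquad\theta\leq o(1)Y+M^{-C_1-3}.
\]
For $\sigma=\sigma_1$ we have $qV_1=y_{\sigma_1}(\sigma_1g_1)-y_{\sigma_1}(\sigma_1g_1')$. The $\ell$-th coefficient of $1/q$ is at most $(\ell+1)^j$ in modulus, because $|\lambda_i|\leq1$. As $V_1$ is visible and $R_0>1$, this gives $M^{-C_1}\leq(K+1)^{j+1}|qV_1|_{R_0}\leq M^{o(1)}(Y+2\theta)$. Both claims follow.
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:low}.}
The heads $b,b'$ are not carried by the explored vertices. Iterating the first identity of \eqref{eq:rec} $L$ times, and using $\sum_u\epsilon_uw_u=0$, we get
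\[
\frac{F_\sigma}Z\,U=z^L\sum_u\epsilon_uw_u\,y_\sigma(\sigma a_u),\qquad\frac{F_\sigma}Z\,V_i=y_\sigma(\sigma g_i)-y_\sigma(\sigma g_i').
\]
Every series $x$ satisfies $|z^Lx|_{R_0}\geq R_0^L\big(|x|_{R_0}-(R_0/R_1)^{K-L}\|x\|_{R_1}\big)$. By \eqref{eq:K} and Lemma \ref{lem:y}, it follows that
\[
\Big|\frac{F_\sigma}ZU\Big|_{R_0}\geq\Big|\sum_ut_uy(\sigma a_u)\Big|_{R_0}-o(Y),\qquad
\Big|\frac{F_\sigma}ZV_i\Big|_{R_0}\leq|y(\sigma g_i)-y(\sigma g_i')|_{R_0}+o(Y).
\]
We apply Lemma \ref{lem:sample}, noting that $\omega_u\geq B^{-2L}$ and $\sqrt A/4=2C_0^2$. For $n$ large, with conditional probability at least $1/50$,
\begin{equation}\label{eq:win}
|F_\sigma U/Z|_{R_0}>C_0^2\max_i|F_\sigma V_i/Z|_{R_0}.
\end{equation}

It remains to remove the dependence of $Z$ on the data. For each $s$-tame matching $\sigma$, choose a witness $\sigma_0$ once and for all, and put $\mathsf N_\sigma(x)=|F_\sigma x/Z_{\sigma_0}|_{R_0}$. On $\cG$, Lemma \ref{lem:Z}(b) shows that $\mathsf N_\sigma(x)$ is within a factor $C_0$ of $|F_\sigma x/Z|_{R_0}$. So \eqref{eq:win} implies $\mathsf N_\sigma(U)>\max_i\mathsf N_\sigma(V_i)$. Removing the conditioning,
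\[
\Pp\big(\sigma\text{ is $s$-tame and }\mathsf N_\sigma(U)>\max_i\mathsf N_\sigma(V_i)\big)\geq\eta/50>1/J .
\]
But $\mathsf N_\sigma$ depends only on $\sigma$, and $U,V_1,\dots,V_J$ are independent and identically distributed given $(\sigma,b,b')$. So this probability is at most $1/(J+1)$. This contradiction proves Proposition \ref{prop:low}. \qed

\appendix

\section{Algebraic tools.}\label{app:alg}

\subsection{Orthogonality of exterior powers.}
Let $\Theta$ be a uniform $k\times k$ permutation matrix minus $k^{-1}\one\one^\top$, and let $V=\one^\perp$. Then $\wedge^i\Theta$ is the representation of the symmetric group on $\wedge^iV$, extended by zero on the orthogonal complement. For $0\leq i\leq k-1$, these representations are irreducible over $\mathbb C$ and pairwise non-isomorphic, of dimension $\binom{k-1}i$; they correspond to the hook partitions \cite[Proposition 3.12 and Exercise 4.6]{FH91}. Let $T^\circ$ be the compression of a matrix $T$ to $\wedge^iV$. Schur's orthogonality relations read
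\begin{equation}\label{eq:schur}
\E|\tr(\wedge^i\Theta\,T)|^2=\frac{\|T^\circ\|_{\mathrm{HS}}^2}{\binom{k-1}i},\qquad
\E\big[\tr(\wedge^i\Theta\,T)\,(\wedge^{i'}\Theta)^\top\big]=\one_{\{i=i'\}}\frac{T^\circ}{\binom{k-1}i},
\end{equation}
where $\|\cdot\|_{\mathrm{HS}}$ is the Hilbert--Schmidt norm. In particular $\E\wedge^i\Theta=0$ for $i\geq1$.

\subsection{Proof of Lemma \ref{lem:coset}.}
Let $\bar\Sigma$ be the average of $\Sigma$ over $\cC$. Then $\Sigma-\bar\Sigma$ equals $\Theta_\sigma=\Pi\Theta_\sigma\Pi$ on $S\times S'$ and vanishes elsewhere. Put $\bar\sG=zQ(I-z\bar\Sigma Q)^{-1}$ and $H=\Pi\bar\sG_{S'S}\Pi$. The resolvent identity $\sG_\sigma=\bar\sG+\bar\sG(\Sigma-\bar\Sigma)\sG_\sigma$ gives the second part of \eqref{eq:coset}. Next, by \eqref{eq:F},
\[
F_\sigma=\frac{\det(I-z\bar\Sigma Q)}{1-z}\det(I-\Theta_\sigma H),\qquad
\det(I-\Theta_\sigma H)=\sum_i(-1)^i\tr(\wedge^i\Theta_\sigma\wedge^iH).
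\]
The last sum has average $1$ over $\cC$. So the prefactor is $\bar F$, and the first part of \eqref{eq:coset} follows.

For $1\leq i\leq k-1$, \eqref{eq:schur} shows that $\bar F\wedge^iH$ is $(-1)^i\binom{k-1}i$ times the average over $\cC$ of $(F_\sigma-\bar F)(\wedge^i\Theta_\sigma)^\top$. Also $\wedge^kH=0$. So $\bar F$ times any minor of $H$ of positive order is a linear combination of the required kind.

Finally, $H_\sigma=H(I-\Theta_\sigma H)^{-1}$. Hence $-F_\sigma H_\sigma(f,e)$ is the derivative of $\Theta\mapsto\bar F\det(I-\Theta H)$ with respect to the entry $(e,f)$, taken at $\Theta_\sigma$. By the expansion above, it is $\bar F$ times a linear combination of minors of $H$ of positive order, with bounded coefficients. \qed

\subsection{Division by a polynomial.}

\begin{lem}\label{lem:div}
Let $q$ be a product of $j$ factors $1-\lambda z$. For every series $x$,
\[
|x|_{R_0}\leq(K+j)^j\big(|qx|_{R_0}+(1+R_1\max|\lambda|)^j(R_0/R_1)^K\|x\|_{R_1}\big).
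\]
\end{lem}

\begin{proof}
Let $u$ be a polynomial of degree at most $d$ and let $\mu\in\mathbb C$. For the $\ell^2$ norm of the coefficients, $|u|\leq(d+1)|(1-\mu z)u|$. Indeed, if $|\mu|\leq1$, multiply by $\sum_{i\leq d}(\mu z)^i$ and truncate; if $|\mu|>1$, first reverse the order of the coefficients.

We may assume that $x$ is a polynomial of degree at most $K$. After rescaling $z$ by $R_0$, apply this inequality $j$ times. It bounds $|x|_{R_0}$ by $(K+j)^j$ times the untruncated norm of $qx$. The terms of $qx$ of degree larger than $K$ account for the second term in the parenthesis.
\end{proof}

\section{Proofs of the probabilistic lemmas.}\label{app:prob}

\subsection{Proof of Lemma \ref{lem:vis}.}\label{app:vis}
Call a vertex \emph{small} if both its degrees are at most $B$; this constant is unrelated to that of Section \ref{sec:leaves}. Since $\sum_kkp_k>1$, by \eqref{H} we can fix $B$ and $c>0$ such that $\sum_{v\text{ small}}d_v^-d_v^+\geq(1+2c)M$.

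\subsubsection*{Many pairs are joined by a short path.}
Run a breadth-first exploration from $k$ independent uniform heads, which are distinct with high probability. They form the initial queue, and their vertices are marked. At each step, remove the first head from the queue and reveal its tail. If this tail is on an unmarked small vertex, mark that vertex and append its heads to the queue.

Let $\beta=c/(2B^2)$. The tails of unmarked small vertices are unmatched. So during the first $\beta M$ steps, the number of heads appended has conditional mean at least $1+2c-B^2(\beta M+k)/M\geq1+c$, and it is at most $B$. By Azuma's inequality, the probability that the queue has length at most $ct/2$ at some step $t\leq\beta M$ is at most
\[
\sum_{t\geq1}\exp\big(-(k+ct/2)^2/(C_Bt)\big),
\]
where $C_B$ depends only on $B$. We fix $k$ so that this is less than $\eps_0/8$. Outside this event, a generation completed at step $t$ is followed by a generation of size at least $ct/2$. So at least $\beta M/2$ heads are appended within $C\log M$ generations.

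Let $\mathcal P$ be the set of pairs of heads $(a,b)$ joined by a sequence $a=e_0,\dots,e_\ell=b$, with $1\leq\ell\leq C\log M$, in which $\sigma e_{i-1}$ and $e_i$ are on a common small vertex for each $i$. Such a pair satisfies $X^\ell(a,b)\geq B^{-\ell}$. Given $\sigma$, the expected number of heads joined in this way to the $k$ initial heads is at most $k|\mathcal P|/M$. If $|\mathcal P|<\beta M^2/(4k)$, the exploration thus fails with conditional probability at least $1/2$. Therefore, with probability at least $1-\eps_0/2$,
\begin{equation}\label{eq:P}
|\mathcal P|\geq\beta M^2/(4k).
\end{equation}

\subsubsection*{From entries to double differences.}
Fix $\sigma$ satisfying \eqref{eq:P}. Write $\Gamma_\ell(a,a';b,b')$ for the $\ell$-th coefficient of $\Gamma_\sigma(\sigma a,\sigma a';b,b')$. For $(a,b)\in\mathcal P$, put $u_\ell=X^\ell(a,b)$ and $\theta=\sum_{b'}X(b',b)\leq B$. All but $(B+B^2)M$ of these pairs satisfy $u_1=u_2=0$, and we keep only those. For $\ell\geq1$,
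\[
u_{\ell+2}-(1+\theta)u_{\ell+1}+\theta u_\ell=\sum_{a',b'}X(a,a')X(b',b)\,\Gamma_\ell(a',a;b',b).
\]
Let $t$ be the largest $|\Gamma_\ell(a',a;b',b)|$ with $X(a,a')X(b',b)>0$ and $\ell\leq C\log M$. By induction, $u_\ell\leq(4B)^\ell t$ in this range of $\ell$. Hence $t\geq(4B^2)^{-C\log M}$.

For any heads $o,o'$, the number $\Gamma_\ell(a',a;b',b)$ is a signed sum of the four numbers $\Gamma_\ell(\tilde a,o;\tilde b,o')$ with $\tilde a\in\{a,a'\}$ and $\tilde b\in\{b,b'\}$. So one of these four series is visible, for a suitable constant $C_1$. The vertices of $\sigma a$ and of $b$ are small, so a given $(\tilde a,\tilde b)$ arises from at most $(B+1)^2$ pairs $(a,b)$. Thus a fixed positive proportion of all quadruples of heads give a visible series. Since $\cE$ and \eqref{eq:P} hold together with probability at least $\eps_0/2$, the lemma follows. \qed

\subsection{Proof of Lemma \ref{lem:brw}.}
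We have $R_0^\theta\E[D_\infty^{1-\theta}]>1$ for all $\theta\in[0,2]$. On $[1,2]$ this is the inequality $R_0\ri>1$. On $[0,1]$ it follows from $R_0>1$ and $p_1<1$. By monotone convergence and compactness, there is $B_0$ such that
\[
\psi(\theta)=\log\sum_{d\leq B_0}dp_d(R_0/d)^\theta>0\qquad(0\leq\theta\leq2).
\]
Prune the tree by deleting the descendants of every individual with more than $B_0$ children, and let $W_L'\leq W_L$ be the corresponding sum.

Let $\theta$ minimise $\psi$ on $[0,2]$, so that $\theta\psi'(\theta)\leq0\leq(2-\theta)\psi'(\theta)$. Let $S_L$ be the random walk whose steps equal $\log(R_0/d)$ with probability $e^{-\psi(\theta)}dp_d(R_0/d)^\theta$, for $d\leq B_0$. Its drift is $\psi'(\theta)$. By the law of large numbers,
\[
\E W_L'=e^{L\psi(\theta)}\,\E\min\{e^{-\theta S_L},e^{(2-\theta)S_L}\}\geq e^{L\psi(\theta)-o(L)} .
\]
Fix $L_0$ with $\mu=\E W_{L_0}'>1$.

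Cut the ancestral line of an individual of generation $iL_0$ of the pruned tree into $i$ blocks of length $L_0$. Multiply the $i$ numbers $\min\{1,R_0^{2L_0}w^2\}$, where $w$ is the weight of a block, and let $T_i$ be the sum of these products over the generation. Since $\min\{1,xy\}\geq\min\{1,x\}\min\{1,y\}$, we have $W_{iL_0}\geq T_i$. Given the first $iL_0$ generations, $T_{i+1}$ has mean $\mu T_i$. Its conditional variance is at most $T_i\operatorname{Var}W_{L_0}'$, because the products are at most $1$. So $T_i/\mu^i$ has mean $1$ and is bounded in $L^2$. By the Paley--Zygmund inequality, $\Pp(W_{iL_0}\geq\mu^i/2)\geq c_0>0$ for all $i$.

Finally, choose $k$ with $(1-c_0)^k\leq\eps/2$. The generations of the unpruned tree grow to infinity almost surely. So there are $L_1$ and $c>0$ such that, with probability at least $1-\eps/2$, generation $L_1$ contains $k$ individuals with $\min\{1,R_0^{2L_1}w_u^2\}\geq c$. Their subtrees are independent. Hence $\Pp(W_{L_1+iL_0}\geq c\mu^i/2)\geq1-\eps$, and we take $i$ large. \qed

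\subsection{Proof of Lemma \ref{lem:sample}.}
Put $\ell_u=|y(\sigma a_u)-y(\sigma h_u)|$ and $\ell_i'=|y(\sigma g_i)-y(\sigma g_i')|$. Let $T=\sum_u\omega_u\ell_u^2$ and $W=\sum_u\omega_u$.

Take two points of $S'$ whose images are at distance $Y$. One of them, say $f$, has its image at distance at least $Y/2$ from the images of at least half of $S'$. The point $\sigma^{-1}f$ lies in a pair $\{a_u,h_u\}$ with probability $N/(N+J+1)\geq1/2$, since $N\geq W\geq J+1$. Given $\sigma^{-1}f$, the image under $\sigma$ of its partner is uniform on $S'\setminus\{f\}$. So $\max_u\ell_u\geq Y/2$ with probability at least $1/4$.

The variables $\ell_u,\ell_i'$ are exchangeable. Exchanging $\ell_u$ and $\ell_i'$ and using $\omega_u\leq1$, we get
\[
\E\frac{\ell_i'^2}{T+\ell_i'^2}=\E\frac{\ell_u^2}{T+(1-\omega_u)\ell_u^2+\omega_u\ell_i'^2}\leq\E\frac{\ell_u^2}T ,
\]
with the convention $0/0=0$. Multiplying by $\omega_u$ and summing over $u$ bounds the left side by $1/W$. By Markov's inequality, $\Pp(0<T\leq A\ell_i'^2)\leq(A+1)/W\leq1/(8J)$. So with probability at least $1/8$,
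\begin{equation}\label{eq:T}
T\geq A\max_i\ell_i'^2\qquad\text{and}\qquad T\geq\tfrac14Y^2\min_u\omega_u .
\end{equation}

Now condition on the unordered images of all the pairs, which determine \eqref{eq:T}. Then $x=x_0+\sum_u\xi_ux_u$, with independent uniform signs $\xi_u$ and $|x_u|=|t_u|\ell_u/2$. Thus $\E|x|^2\geq T/4$. Multiplying $x_0$ by one more independent sign does not change the law of $|x|$, and expanding gives $\E|x|^4\leq3(\E|x|^2)^2$. By the Paley--Zygmund inequality, $|x|^2\geq T/16$ with conditional probability at least $3/16$. Together with \eqref{eq:T}, this gives the conclusion with probability at least $3/128>1/50$. \qed

\end{document}
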